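\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{On compactness in symplectic field theory\\ without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The compactness theorem of symplectic field theory and the convergence of finite-energy curves at their punctures are known when the closed Reeb orbits are nondegenerate or Morse--Bott. For general smooth contact forms they fail. We prove both, for curves in symplectizations, when the contact form is real-analytic, with no assumption on its closed orbits. More generally we allow any stable Hamiltonian structure whose $2$-form is quasianalytic. The almost complex structure is only required to be smooth. The proof combines a gradient inequality for the action with a deformation of the action which controls the motion along the Reeb direction.

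We then show that in a quasianalytic family of contact forms the necks have uniformly bounded length, so that curves converge to cascades however degenerate the limit form is. The regularity assumption is optimal: asymptotic limits are unique for all contact forms in a Denjoy--Carleman class if, and only if, the class is quasianalytic.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem and earlier results}

Let $Y$ be a closed real-analytic manifold of dimension $2n+1\ge3$. A \emph{stable Hamiltonian structure} on $Y$ is a pair $(\omega,\lambda)$ of a smooth closed $2$-form and a smooth $1$-form such that $\lambda\wedge\omega^n$ is a volume form and $\ker\omega\subset\ker d\lambda$. The main example is $(d\lambda,\lambda)$ with $\lambda$ a contact form. The Reeb field $R$ spans $\ker\omega$ and satisfies $\lambda(R)=1$. Let $\pi$ be the projection onto $\xi=\ker\lambda$ along $R$, and let $J$ be a smooth complex structure on $\xi$ with $\omega(v,Jv)>0$ for $v\neq0$. We study maps $\tu=(a,u)$ from a Riemann surface to $\R\times Y$ which satisfy, in holomorphic coordinates $s+it$,
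\begin{equation}\label{CR}
a_s=\lambda(u_t),\qquad a_t=-\lambda(u_s),\qquad \pi u_s+J\pi u_t=0.
\end{equation}
We call them \emph{solutions}. Their \emph{area} and their \emph{energy} are
\[
E_\omega(\tu)=\int u^*\omega,\qquad E(\tu)=E_\omega(\tu)+\sup_\phi\int\phi(a)\,da\wedge u^*\lambda,
\]
where $\phi\ge0$ ranges over the test functions on $\R$ of integral one. In the contact case $E$ is equivalent to Hofer's energy.

Hofer \cite{Ho} discovered that near a puncture of a finite-energy solution, the loops $u(s,\cdot)$ approach closed Reeb orbits along subsequences. To build a theory on this fact one has to answer two questions.
\begin{itemize}
\item[--] \emph{Does an end converge to a single parametrized orbit?}
\item[--] \emph{When a sequence of curves breaks, do the pieces match, or can a long cylinder of small area drift from one orbit to another?}
\end{itemize}

\noindent\textbf{Nondegenerate and Morse--Bott flows.} Hofer, Wysocki and Zehnder settled both questions for nondegenerate orbits \cite{HWZ1,HWZ02}. The Morse--Bott case is due to them \cite{HWZ4} and to Bourgeois \cite{Bo}; see \cite{GV} for a recent proof of the convergence of ends. These results underlie the compactness theorems of Bourgeois, Eliashberg, Hofer, Wysocki and Zehnder \cite{BEHWZ} and of Cieliebak and Mohnke \cite{CM}, which both assume the Morse--Bott condition. When a Morse--Bott form is approximated by suitable nondegenerate ones, the limits are cascades \cite{Bo}, \cite[\S11.2]{BEHWZ}.

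\smallskip
\noindent\textbf{Degenerate flows.} The degenerate case was already raised in \cite{HWZ1}. Siefring \cite{Sie} showed that every cooriented contact structure has a smooth contact form with a finite-energy plane whose limit set is a torus. Some hypothesis is therefore needed. The Morse--Bott condition is a hypothesis on the dynamics: it typically fails at bifurcations, and it can rarely be verified for a given mechanical system. Such systems, on the other hand, are usually real-analytic. To our knowledge the two questions have remained open for analytic forms.

\smallskip
\noindent\textbf{Gradient inequalities.} Simon \cite{Sim} introduced the inequality of {\L}ojasiewicz \cite{Lo} into the study of uniqueness of limits, and Morgan, Mrowka and Ruberman \cite{MMR} applied it to instantons on cylinders. The closest result in symplectic geometry is due to Solomon and Verbitsky \cite{SV}. They proved a {\L}ojasiewicz inequality for the action of short paths between analytic Lagrangians, and deduced that holomorphic polygons extend continuously to their corners. For \eqref{CR} there is an additional difficulty. The area only sees $\pi u_s$, so the action does not control the sliding of the loops along the orbits.

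\subsection{Main results}

Suppose that $\omega$ is real-analytic, or belongs to a quasianalytic Denjoy--Carleman class. Nothing beyond smoothness is asked of $\lambda$ and $J$. We prove the following.
\begin{itemize}
\item[--] Every finite-energy end converges to a single parametrized orbit, at a polynomial rate (Theorem~\ref{ends}).
\item[--] Sequences of curves with bounded topology and energy subconverge to broken curves whose pieces match, with no loss of area (Theorem~\ref{compact}).
\item[--] In a quasianalytic family of contact forms, necks have uniformly bounded length and curves subconverge to cascades (Theorem~\ref{family}, Corollary~\ref{cascade}).
\end{itemize}
The first two statements also hold for smooth structures whose orbits are Morse--Bott or isolated of finite order. In the opposite direction, we show that uniqueness of limits fails in every non-quasianalytic class (Corollary~\ref{sharp}). We do not consider curves with boundary.

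The argument has three stages.
\begin{enumerate}
\item Up to quadratic errors, the action near a closed orbit is a function of $2n$ variables whose gradient is dominated by the displacement of the return map. This yields a gradient inequality for the action.
\item We add to the action a small cross term between $a$ and $\lambda(u_t)$. The derivative of the new functional controls the full velocity of the loop. Cross terms of this kind were used by Haraux and Jendoubi \cite{HJ} for damped oscillators. The fact that a gradient inequality survives such a quadratic correction is the mechanism of B\'egout, Bolte and Jendoubi \cite[\S3.3]{BBJ}.
\item A scalar differential inequality then bounds the length of the middle of a long cylinder, uniformly over all cylinders of small area and bounded energy. Compactness follows by a bubbling analysis.
\end{enumerate}

\noindent\textbf{Notation.} We set $S^1=\R/\Z$. A \emph{closed orbit} is a loop $\gamma:S^1\to Y$ with $\dot\gamma=TR(\gamma)$ for some $T\in\R$, called its period. Constant loops, for which $T=0$, are included. Tangent vectors to $Y$ are measured by $|v|^2=\lambda(v)^2+\omega(\pi v,J\pi v)$, and $\R\times Y$ has the product metric. The norm of $L^2(S^1)$ is $\|\cdot\|$. The norms $\|\cdot\|_{C^m}$ are taken in the variable $t$, through a fixed analytic embedding of $Y$ in Euclidean space. The letter $\cC$ denotes a Denjoy--Carleman class; the reader may keep in mind the real-analytic class.

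Section~\ref{S2} establishes the gradient inequality and Section~\ref{S3} the estimate on long cylinders. The main theorems are proved in Section~\ref{S4}. Applications and counterexamples are in Section~\ref{S5}. The Appendix gathers what we need about Denjoy--Carleman classes.

\section{Structural results: a gradient inequality for the action}\label{S2}

Let $\gamma_0$ be a closed orbit. Its image is a circle or a point, so $\omega=d\beta$ in a neighborhood of it. For smooth loops in this neighborhood we set
\[
\cA(\gamma)=\int_{S^1}\gamma^*\beta,\qquad \ell(\gamma)=\int_{S^1}|\omega(\dot\gamma,\cdot)|\,dt.
\]

\begin{defi}[\textbf{{\L}ojasiewicz property}]\label{defL}
The form $\omega$ has the \emph{{\L}ojasiewicz property at} $\gamma_0$ if there are $\theta\in(0,\frac12)$ and $C>0$ such that
\begin{equation}\label{Loj}
|\cA(\gamma)-\cA(\gamma_0)|^{1-\theta}\le C\ell(\gamma)
\end{equation}
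for all smooth loops $\gamma$ with $\ell(\gamma)\le1$ in some $C^0$-neighborhood of $\gamma_0$. It has the \emph{{\L}ojasiewicz property} if this holds at every closed orbit.
\end{defi}

The property does not depend on $\beta$, and $\theta$ may always be decreased.

\subsection{Reduction to finite dimension}

Define a vector field $X$ spanning $\ker\omega$ by $i_X\mathrm{vol}=\omega^n$, where $\mathrm{vol}$ is an analytic volume form, and let $\phi^\tau$ be its flow. Let $\iota$ be an analytic embedding of a small ball $D\subset\R^{2n}$, transverse to $X$, with $\iota(0)=\gamma_0(0)$. Put
\[
\Phi(\tau,x)=\phi^\tau(\iota(x)).
\]
Then $\gamma_0(t)=\Phi(\tau_0(t),0)$ for $t\in[0,1]$, with $\tau_0$ monotone and $\tau_0(0)=0$. Choose an open interval $I$ slightly larger than $\tau_0([0,1])$. If $D$ is small, $\Phi$ is a local diffeomorphism from a neighborhood of $\overline{I\times D}$ into the domain of $\beta$.

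The point $y_1=(\tau_0(1),0)$ has the same image as $(0,0)$. Hence there is a local diffeomorphism $\Theta$, defined near $y_1$, with
\[
\Theta(y_1)=(0,0),\qquad \Phi\circ\Theta=\Phi.
\]
It preserves $\partial_\tau$, so its second component depends only on $x$. This component is the \emph{return map} $P(x)$. If $\gamma_0$ is constant, $P$ is the identity.

\begin{prop}[\textbf{A finite-dimensional model for the action}]\label{model}
There are an arbitrarily small compact box $Q$ centered at $0\in\R^{2n}$, a smooth function $S$ near $Q$ with $S(0)=\cA(\gamma_0)$, a $C^0$-open neighborhood $\cU$ of $\gamma_0$ and $C>0$ with the following properties.
\begin{itemize}
\item[$(i)$] $|\nabla S(x)|\le C|P(x)-x|$ on $Q$.
\item[$(ii)$] For each smooth $\gamma\in\cU$ there is $x\in Q$ such that
\[
|P(x)-x|\le C\ell(\gamma),\qquad |\cA(\gamma)-S(x)|\le C\ell(\gamma)^2.
\]
\item[$(iii)$] If $\omega$ is of class $\cC$, so is $S$.
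\item[$(iv)$] Let $(\lambda_q)$ be a family of contact forms, of class $\cC$ jointly in $q\in\R^d$ and the point of $Y$, and let $\omega=d\lambda_p$. Then $(i)$ and $(ii)$ hold for $d\lambda_q$, with $\beta=\lambda_q$, for all $q$ near $p$. The objects $Q,\cU,C$ do not depend on $q$, and $S$ is of class $\cC$ in $(q,x)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Omega=\Phi^*\omega$. Its kernel is spanned by $\partial_\tau$. Writing $v_x$ for the $x$-component of a vector $v$, we therefore have on $I\times D$
\begin{equation}\label{Om}
|\Omega(v,w)|\le C|v_x||w_x|,\qquad |v_x|\le C|\Omega(v,\cdot)|.
\end{equation}

\noindent\textbf{Step 1.} For $y=(\tau,x)$ near $y_1$, consider the segment $c_y(t)=(1-t)\Theta(y)+ty$. The path $\Phi\circ c_y$ is closed; let $S(y)$ be its action. For $y=y_1$ this path is a reparametrization of $\gamma_0$, so $S(y_1)=\cA(\gamma_0)$. Since we vary closed loops, the first variation has no boundary term:
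\begin{equation}\label{dS}
dS(y)v=\int_0^1\Omega_{c_y(t)}\big((1-t)\,d\Theta(y)v+tv,\ y-\Theta(y)\big)\,dt.
\end{equation}
This vanishes for $v=\partial_\tau$, so $S$ is a function of $x$ alone. The $x$-component of $y-\Theta(y)$ is $x-P(x)$, and $(i)$ follows from \eqref{Om}.

\noindent\textbf{Step 2.} A loop $\gamma$ which is $C^0$-close to $\gamma_0$ lifts through $\Phi$ to a path $c(t)=(\tau(t),x(t))$ close to $(\tau_0(t),0)$. Set $y=c(1)$ and $x=x(1)$. As $\gamma$ is closed, $c(0)=\Theta(y)$. By \eqref{Om},
\[
|P(x)-x|\le l:=\int_0^1|\dot x(t)|\,dt\le C\ell(\gamma).
\]
The paths $c$ and $c_y$ have the same endpoints. Let $x_y(t)$ be the $x$-component of $c_y(t)$; then $|x(t)-x_y(t)|\le2l$ and $|\dot x_y|\le l$. Stokes' formula on the linear homotopy from $c_y$ to $c$, together with \eqref{Om}, gives
\[
|\cA(\gamma)-S(x)|\le C\int_0^1|x(t)-x_y(t)|\big(|\dot x(t)|+|\dot x_y(t)|\big)\,dt\le Cl^2.
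\]
This is $(ii)$.

\noindent\textbf{Step 3.} If $\omega$ is of class $\cC$, then so are $X$, $\Phi$, $\Theta$ and $\Omega$, by property (A1) of the Appendix. By \eqref{dS} so is $dS$, and hence $S$. For a family, keep $\iota$, $I$ and $D$ fixed. Then $\Phi$, $\Theta$ and $\beta$ are of class $\cC$ jointly with $q$, and Steps 1 and 2 are uniform for $q$ near $p$.
\end{proof}

\subsection{Structures having the {\L}ojasiewicz property}

\begin{thm}[\textbf{Gradient inequality for the action}]\label{grad}
The form $\omega$ has the {\L}ojasiewicz property at $\gamma_0$ in each of the following cases.
\begin{itemize}
\item[$(a)$] $\omega$ belongs to a quasianalytic class $\cC$; for instance, $\omega$ is real-analytic.
\item[$(b)$] $\gamma_0$ is Morse--Bott: $P$ fixes pointwise a submanifold $F\ni0$ with $T_0F=\ker(dP(0)-\mathrm{Id})$. This includes constant loops.
\item[$(c)$] $\gamma_0$ is isolated of finite order: $|P(x)-x|\ge c|x|^N$ near $0$, for some $c>0$ and some integer $N\ge1$.
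\end{itemize}
\end{thm}

\begin{proof}
Write $\delta(x)=|P(x)-x|$. If $\ell\le1$ and $\theta\le\frac12$, then $(\ell^2)^{1-\theta}\le\ell$. By Proposition~\ref{model}$(ii)$, it is thus enough to find $\theta$ such that $|S(x)-S(0)|^{1-\theta}\le C\delta(x)$ near $0$.

In case $(a)$, apply Lemma~\ref{talweg}$(ii)$ to $S$ and use $|\nabla S|\le C\delta$.

In case $(b)$, $\nabla S$ vanishes on $F$, so $|S(x)-S(0)|\le C\,\mathrm{dist}(x,F)^2\le C\delta(x)^2$.

In case $(c)$, let $\hat S$ be the Taylor polynomial of $S$ of degree $2N$. Then $|S-\hat S|\le C\delta^2$ and $|\nabla\hat S|\le C\delta$, and we apply Lemma~\ref{talweg}$(ii)$ to $\hat S$.
\end{proof}

\section{Holomorphic cylinders as quasi-gradient systems}\label{S3}

Every solution satisfies $|\tu_s|=|\tu_t|$; we denote this quantity by $|d\tu|$. Moreover
\begin{equation}\label{lap}
\omega(u_s,u_t)=|\pi u_s|^2,\qquad \Delta a=d\lambda(\pi u_s,\pi u_t),\qquad |\Delta a|\le C_0|\pi u_s|^2,
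\end{equation}
where $C_0$ depends only on $(\omega,\lambda,J)$. For a solution on a cylinder we introduce
\[
\bar a(s)=\int_{S^1}a\,dt,\qquad b=a-\bar a,\qquad T(s)=\bar a'(s)=\int_{S^1}\lambda(u_t)\,dt,
\]
\[
g(s)=\|\pi u_s\|,\qquad G(s)^2=g(s)^2+\|b_s\|^2+\|b_t\|^2.
\]
Since $b_s=\lambda(u_t)-T$ and $b_t=-\lambda(u_s)$, we have
\begin{equation}\label{GG}
G=\|\tu_s-T\partial_a\|=\|\tu_t-TR\|,\qquad |T'|\le C_0g^2.
\end{equation}
So $G$ measures both the speed of the loop and its failure to be a closed orbit. If $|d\tu|\le K$, then $G$, $|T|$ and $|b|$ are at most $K$.

\subsection{Elliptic estimates}

By elliptic regularity, a bound on $|d\tu|$ gives interior bounds on all derivatives. Solutions with bounded gradient therefore subconverge in $C^\infty_{\mathrm{loc}}$ after translations in $a$. The next lemma is standard \cite{Ho,BEHWZ}. We recall its proof to show that the closed orbits play no role in it.

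\begin{lem}[\textbf{Small area bounds the gradient}]\label{eps}
For each $E>0$ there are $\hbar,K>0$ such that every solution on the unit disc with $E(\tu)\le E$ and $E_\omega(\tu)\le\hbar$ satisfies $|d\tu(0)|\le K$. In particular, a nonconstant solution on $\C$ with energy at most $E$ has area larger than $\hbar$.
\end{lem}

\begin{proof}
Otherwise there are solutions with $E_\omega(\tu_k)\to0$ and $|d\tu_k(0)|\to\infty$. Hofer's rescaling argument produces a nonconstant solution $(a,v)$ on $\C$ with bounded gradient, energy at most $E$ and $\pi\,dv=0$. By \eqref{lap}, $a$ is harmonic, hence affine, and it is nonconstant by \eqref{CR}. Then $\int\phi(a)|\nabla a|^2=\infty$, which contradicts the energy bound. For the last assertion, apply the estimate to $z\mapsto\tu(z_0+rz)$ and let $r\to\infty$.
\end{proof}

\begin{lem}[\textbf{From $L^2$ to $C^m$}]\label{Cm}
If $|d\tu|\le K$ on $[s_0-1,s_0+1]\times S^1$, then
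\[
\|\tu_s(s_0,\cdot)-T(s_0)\partial_a\|_{C^m}\le C_m\int_{s_0-1}^{s_0+1}G\,ds,
\]
where $C_m$ depends only on $m$, $K$ and $(\omega,\lambda,J)$.
\end{lem}

\begin{proof}
Equation \eqref{CR} reads $\tu_s+\tilde J(u)\tu_t=0$, where $\tilde J$ does not depend on $a$. In local charts, both $\tu_s$ and $\partial_a$ solve the linear elliptic system
\[
\zeta_s+\tilde J(u)\zeta_t+\big(D\tilde J(u)\zeta\big)\tu_t=0,
\]
and so does $\zeta=\tu_s-T(s_0)\partial_a$. The coefficients are bounded with all their derivatives for $|s-s_0|\le\frac12$. Interior estimates bound $\zeta(s_0,\cdot)$ in $C^m$ by the $L^1$ norm of $\zeta$. Finally \eqref{GG} gives $\|\zeta(s)\|\le G(s)+C_0K\int_{s_0-1}^{s_0+1}G$.
\end{proof}

The constants in both lemmas, and $C_0$, are uniform along any sequence of data $(\omega_k,\lambda_k,J_k)$ converging in $C^\infty$. The proofs are the same.

\subsection{A deformation of the action}

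Along a solution the action has derivative $g^2$, which does not control $G$. We correct it by the term
\[
B(s)=\int_{S^1}b\,b_s\,dt=\int_{S^1}(a-\bar a)\,\lambda(u_t)\,dt.
\]

\begin{prop}[\textbf{The deformed action}]\label{deform}
Let $\tu$ be a solution on a cylinder with $|d\tu|\le K$, and let $\kappa=1/(1+C_0K)$. Suppose that $\omega=d\beta$ along $u$, and put $A(s)=\cA(u(s,\cdot))+\kappa B(s)$. Then
\begin{equation}\label{AG}
A'\ge\kappa G^2,\qquad |B|\le G^2.
\end{equation}
\end{prop}

\begin{proof}
We have $b_{ss}=\Delta a-b_{tt}-T'$, and $b$ has mean zero. Integrating by parts and using \eqref{lap},
\[
B'=\|b_s\|^2+\|b_t\|^2+\int_{S^1}b\,\Delta a\,dt\ \ge\ \|b_s\|^2+\|b_t\|^2-C_0Kg^2.
\]
Adding $\frac{d}{ds}\cA(u(s,\cdot))=g^2$ and using $1-\kappa C_0K=\kappa$ gives the first inequality. The second follows from Wirtinger's inequality $\|b\|\le\|b_t\|$.
\end{proof}

\subsection{Long cylinders of small area}

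For a cylinder $[s_-,s_+]\times S^1$ we write $I_L=[s_-+L,s_+-L]$.

\begin{thm}[\textbf{Long cylinders do not drift}]\label{neck}
Assume that $\omega$ has the {\L}ojasiewicz property, and let $E>0$. There are positive constants $\sigma,\mu,L_0,C,C_m$ with the following property. If $\tu$ is a solution on $[s_-,s_+]\times S^1$ with $E(\tu)\le E$ and $E_\omega(\tu)\le\sigma$, then for all $L\ge L_0$ and $m\ge0$,
\begin{equation}\label{neckest}
\int_{I_L}\|\tu_s-T(s)\partial_a\|_{C^m}\,ds\le C_mL^{-\mu},\qquad \int_{I_L}G^2\,ds\le CL^{-1-2\mu}.
\end{equation}
\end{thm}

The constants do not depend on the length of the cylinder, so the statement also applies to infinite cylinders.

\begin{proof}
\textbf{Step 1: a finite cover.} Take $\sigma\le\hbar$. By Lemma~\ref{eps}, $|d\tu|\le K$ on $I_1\times S^1$, with $K$ depending only on $E$. The closed orbits with period in $[-K,K]$ form a compact set. Cover it by finitely many open $C^0$-balls $\mathcal B(\gamma_i,\rho_i)$ such that \eqref{Loj} holds at $\gamma_i$ on $\mathcal B(\gamma_i,2\rho_i)$, with common constants $\theta$ and $C$.

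We have $\ell(u(s,\cdot))\le CG(s)$. By \eqref{GG} and the Arzel\`a--Ascoli theorem, there is $\delta_0\in(0,1)$ such that, for $s\in I_1$,
\[
G(s)\le\delta_0\ \Longrightarrow\ \ell(u(s,\cdot))\le1\ \text{ and }\ u(s,\cdot)\in\bigcup_i\mathcal B(\gamma_i,\rho_i).
\]

\noindent\textbf{Step 2: $G$ is small away from the ends.} Let $\delta\in(0,\delta_0]$. We claim that $G\le\delta$ on $I_{L_1}$, provided $\sigma$ is small and $L_1\ge2$ is large. If not, there are solutions with $E_\omega(\tu_k)\to0$, and points $s_k$ whose distance to the ends tends to infinity, with $G_k(s_k)>\delta$. After translations, a subsequence converges to a solution on $\R\times S^1$ with bounded gradient and $\pi\,du=0$. Its component $a$ is harmonic with bounded gradient, so $a=Ts+\text{const}$. Hence $G\equiv0$ for the limit, a contradiction.

\noindent\textbf{Step 3: the loops stay in one ball.} Let $s_0\in I_{L_1+1}$, and choose $i$ with $u(s_0,\cdot)\in\mathcal B(\gamma_i,\rho_i)$. Let $I$ be the largest subinterval of $I_{L_1+1}$ containing $s_0$ on which $u(s,\cdot)\in\mathcal B(\gamma_i,2\rho_i)$. On $I$ put
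\[
A=\cA(u(s,\cdot))-\cA(\gamma_i)+\kappa B.
\]
By \eqref{Loj} and \eqref{AG}, and because $2-2\theta\ge1$ and $G\le1$,
\begin{equation}\label{LA}
|A|^{1-\theta}\le CG+G^{2-2\theta}\le CG,\qquad A'\ge\kappa G^2.
\end{equation}
Thus $G\le C|A|^{\theta-1}A'$ wherever $A\neq0$. The zeros of $A$ at which $G>0$ are isolated, since $A'>0$ there. As $A$ is nondecreasing, we get for $s_1<s_2$ in $I$
\begin{equation}\label{len}
\int_{s_1}^{s_2}G\,ds\le C\big(|A(s_1)|^\theta+|A(s_2)|^\theta\big).
\end{equation}
By \eqref{LA}, $|A|\le C\delta$ on $I$. Lemma~\ref{Cm} then shows that the path $s\mapsto u(s,\cdot)$ has $C^0$-length at most $C(\delta^\theta+\delta)$ on $I$, with $C$ independent of $\delta$. Fix $\delta$ so that this is less than $\frac12\min_i\rho_i$, and fix $\sigma$ and $L_1$ as in Step 2. The loops cannot reach the boundary of $\mathcal B(\gamma_i,2\rho_i)$, so $I=I_{L_1+1}$.

\noindent\textbf{Step 4: decay.} By \eqref{LA}, $A'\ge c|A|^{2-2\theta}$ on $I$. Suppose that $[s-r,s+r]\subset I$. If $A(s)>0$, then $A$ stays positive on $[s,s+r]$, where $(A^{2\theta-1})'\le-c(1-2\theta)$. It follows that $A(s)^{2\theta-1}\ge c(1-2\theta)r$. If $A(s)<0$, argue in the same way on $[s-r,s]$. In all cases
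\[
|A(s)|\le Cr^{-1/(1-2\theta)}.
\]
Set $\mu=\theta/(1-2\theta)$, so that $1/(1-2\theta)=1+2\mu$, and set $L_0=2L_1+4$. For $L\ge L_0$ we may take $r=L/2$ at every point of $I_{L-1}$. Then \eqref{len} gives $\int_{I_{L-1}}G\le CL^{-\mu}$, and Lemma~\ref{Cm} yields the first estimate. The second follows by integrating $A'\ge\kappa G^2$.
\end{proof}

\begin{rmk}
In the Morse--Bott case the proof of Theorem~\ref{grad} gives \eqref{Loj} with $\theta=\frac12$. Step 4 then reads $A'\ge c|A|$, and one recovers exponential decay.
\end{rmk}

\section{Convergence and compactness results}\label{S4}

\subsection{Uniqueness of asymptotic limits}

\begin{thm}[\textbf{Ends converge}]\label{ends}
Assume that $\omega$ has the {\L}ojasiewicz property, and let $\tu$ be a finite-energy solution on $[0,\infty)\times S^1$. There are a closed orbit $\gamma$ of period $T\in\R$ and numbers $a_0\in\R$, $\mu>0$ such that, for every $m$,
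\[
\|u(s,\cdot)-\gamma\|_{C^m}+\|a(s,\cdot)-Ts-a_0\|_{C^m}=O(s^{-\mu})\quad\text{as }s\to\infty.
\]
\end{thm}

\begin{proof}
The area of $[s_0,\infty)\times S^1$ is at most $\sigma$ for $s_0$ large, so Theorem~\ref{neck} applies. By \eqref{GG} and \eqref{neckest}, $T(s)$ has a limit $T$, and $T(s)-T=O(s^{-1-2\mu})$. Consequently
\[
\int_s^\infty\|\tu_s-T\partial_a\|_{C^m}=O(s^{-\mu}),
\]
and $(a-Ts,u)$ converges in every $C^m$, at this rate, to a loop $(a_0(t),\gamma(t))$. Since $G\to0$ along a sequence, \eqref{GG} shows that $a_0$ is constant and that $\dot\gamma=TR(\gamma)$.
\end{proof}

\subsection{Compactness}

By a punctured surface we mean a closed connected Riemann surface with finitely many points removed. Given such a surface $S$, with cylindrical coordinates near its punctures, let $S_L$ be the compact surface obtained by cutting each end at $s=L$.

\begin{thm}[\textbf{Compactness without nondegeneracy}]\label{compact}
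Assume that $\omega$ has the {\L}ojasiewicz property. Let $\tu_k$ be solutions on punctured surfaces $\Sigma_k$, with bounded genus, number of punctures and energy. After passing to a subsequence and adding a bounded number of removable punctures, there are finitely many finite-energy solutions $\tv^j$ on punctured surfaces $S^j$, and real numbers $c_k^j$, such that the following holds.

For $L$ large and $k\ge k(L)$, the surface $\Sigma_k$ is the union of copies of the $S^j_L$ and of cylinders, called necks. Each neck joins two boundary circles, or runs from a boundary circle to a puncture, in a pattern independent of $k$ and $L$. Moreover:
\begin{itemize}
\item[$(i)$] On $S^j_L$, the complex structures converge to that of $S^j$, and $(a_k-c^j_k,u_k)\to\tv^j$ in $C^\infty$.
\item[$(ii)$] On each neck, with constants independent of $k$ and $L$,
\[
\int\|\partial_su_k\|_{C^m}\,ds\le C_mL^{-\mu},\qquad\int u_k^*\omega\le CL^{-1-2\mu}.
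\]
\item[$(iii)$] $E_\omega(\tu_k)\to\sum_jE_\omega(\tv^j)$. Two ends joined by a neck have the same limit orbit, parametrized by the coordinate $t$ of the neck. The limit orbit of $\tu_k$ at a puncture converges to the limit orbit of the adjacent end.
\item[$(iv)$] If the orbit of a neck has period $T\ne0$, the increment of $\bar a_k$ along the neck tends to infinity with the sign of $T$. If $T=0$, the oscillation of $a_k$ on the neck is $O(L^{-\mu})$, so that two curves joined by the neck meet at a node.
\end{itemize}
\end{thm}

\begin{proof}
Let $E$ bound the energies. We pass to subsequences freely. Steps 1 and 2 follow the usual scheme \cite{BEHWZ,CM}.

\noindent\textbf{Step 1: gradient bounds.} Adding three punctures, we may assume that $\Sigma_k$ is hyperbolic and of fixed topological type. By the Deligne--Mumford theorem \cite[\S4]{BEHWZ}, $\Sigma_k$ is the union of a fixed compact surface, on which the complex structures converge, and of a fixed number of cylinders. Each cylinder is conformal to $[0,\infty)\times S^1$, or to $[0,R_k]\times S^1$ with $R_k\to\infty$. Choose conformal metrics which converge on the compact part and are the standard flat ones on the cylinders.

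Suppose that $|d\tu_k|$ is not uniformly bounded for these metrics. Hofer's rescaling argument gives holomorphic embeddings $\chi_k$ of discs $D_{\rho_k}$ into $\Sigma_k$, with $\rho_k\to\infty$, such that $\tu_k\circ\chi_k$ converges, after translations, to a nonconstant solution on $\C$. By Lemma~\ref{eps}, there is $\rho$ such that $\chi_k(D_\rho)$ carries area larger than $\hbar$ for $k$ large. We add the puncture $\chi_k(0)$ and start again.

This process stops after at most $E/\hbar$ steps. Indeed, let $\chi_k'$ be found at a later step than $\chi_k$, so that its image avoids $\chi_k(0)$. We claim that for each fixed $\rho$, the discs $\chi_k(D_\rho)$ and $\chi_k'(D_\rho)$ are disjoint for $k$ large. If not, choose intersecting lifts to the unit disc, viewed as the universal cover of the initial surface. By Koebe's distortion theorem,
\[
\chi_k(z)=\chi_k(0)+r_k(z+o(1)),\qquad \chi_k'(z)=\chi'_k(0)+r'_k(z+o(1))
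\]
locally uniformly, for some $r_k,r_k'\in\C\setminus\{0\}$. If $r_k'/r_k\to0$, then $\chi_k^{-1}\circ\chi_k'$ subconverges to a constant, so the limit of $\tu_k\circ\chi'_k$ is constant. If $r_k/r_k'$ is bounded, the image of $\chi'_k$ contains $\chi_k(0)$. Both conclusions are absurd. We may therefore assume that $|d\tu_k|\le K$.

\noindent\textbf{Step 2: the limit curves.} Cut each cylinder along at most $E/\sigma$ circles into pieces of area at most $\sigma$, with $\sigma$ as in Theorem~\ref{neck}. We may assume that the length of each piece is bounded, or tends to infinity, or is infinite. Remove the pieces of the last two kinds. Each remaining component consists of parts of the compact surface and of pieces of bounded length, or of a single circle. On neighborhoods of growing size of such a component, the gradient bound gives convergence, after a translation $c_k^j$, to a solution $\tv^j$ on a punctured surface $S^j$. Its energy is at most $E$ by Fatou's lemma. We may also assume that the rotations relating the coordinates at the two ends of each neck converge. This proves $(i)$.

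\noindent\textbf{Step 3: the necks.} Each neck lies in a piece of area at most $\sigma$, at distance at least $L-C$ from its boundary. Thus $(ii)$ follows from Theorem~\ref{neck}. The ends of the $\tv^j$ converge by Theorem~\ref{ends}. Letting $k\to\infty$ and then $L\to\infty$ in $(i)$ and $(ii)$ gives $(iii)$.

By \eqref{GG} and $(ii)$, $\bar a_k'=T_k(s)$ is uniformly close to $T$ on the neck when $L$ and $k$ are large. The length of the neck tends to infinity or is infinite, which proves $(iv)$ when $T\neq0$.

If $T=0$, all the loops of the neck lie in one flow box of $R$, with coordinates $(\tau,x)$. Since $\lambda(R)=1$ and $i_Rd\lambda=0$, we have $\lambda=d\tau+\lambda_0$ there, where $\lambda_0$ is a form in $x$ alone. Hence
\[
|T_k(s)|=\Big|\oint\lambda_0\Big|\le C\Big(\oint|dx|\Big)^2\le Cg_k(s)^2 .
\]
So $\int|T_k|\,ds\le CL^{-1-2\mu}$, and the first estimate in \eqref{neckest} bounds the oscillation of $a_k$ in $s$. Its oscillation in $t$ on a boundary circle is $O(L^{-\mu})$ by $(i)$ and Theorem~\ref{ends}. This completes $(iv)$.
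\end{proof}

\begin{rmk}
Sorting the curves $\tv^j$ by their heights $c_k^j$, and inserting or deleting trivial cylinders, turns the limit into a holomorphic building in the terminology of \cite{BEHWZ}.
\end{rmk}

\subsection{Families of contact forms}

A degenerate form is often studied through perturbations such as $(1+\varepsilon f)\lambda$. The constants of Theorem~\ref{neck} are not uniform as $\varepsilon\to0$, and necks do drift, already in the Morse--Bott case. We show that they can only drift by a bounded amount.

\begin{thm}[\textbf{Uniform length in quasianalytic families}]\label{family}
Let $(\lambda_q)$ be a family of contact forms on $Y$, of a quasianalytic class $\cC$ jointly in $q\in\R^d$ and the point of $Y$. Let $q_k\to p$, and let $J_k\to J$ in $C^\infty$, where $J_k$ and $J$ are admissible for $\lambda_{q_k}$ and $\lambda_p$. For all $K$ and $m$ there is $C_m$ such that, for $k$ large, every solution for $(d\lambda_{q_k},\lambda_{q_k},J_k)$ on a cylinder $[s_-,s_+]\times S^1$ with $|d\tu|\le K$ satisfies
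\[
\int_{I_1}\|u_s\|_{C^m}\,ds\le C_m.
\]
\end{thm}

\begin{proof}
By Lemma~\ref{Cm}, it is enough to bound $\int G\,ds$. Proposition~\ref{deform} applies on the whole cylinder with $\beta=\lambda_{q_k}$. It gives a function $A=T+\kappa B$ with $A'\ge\kappa G^2$ and $|A|\le\bar A:=K+K^2$.

Cover the closed orbits of $\lambda_p$ with period in $[-K,K]$ by finitely many neighborhoods $\cU_i$ as in Proposition~\ref{model}$(iv)$. Let $S_i(q,x)$ be the corresponding functions, defined for $q$ in a box $\Pi$ centered at $p$ and $x\in Q_i$. By \eqref{GG} and the Arzel\`a--Ascoli theorem, there is $\delta>0$ such that, for $k$ large, $G(s)\le\delta$ implies $u(s,\cdot)\in\cU_i$ for some $i$. For such $s$, Proposition~\ref{model} and \eqref{AG} provide $x\in Q_i$ with
\[
|\nabla_xS_i(q_k,x)|\le CG(s),\qquad |A(s)-S_i(q_k,x)|\le CG(s)^2.
\]
We absorb the error into two extra variables. Put
\[
F_i(q,x,v,w)=S_i(q,x)+v^2-w^2\quad\text{on }\Pi\times Q_i\times[-W,W]^2,
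\]
with $W$ large. There are $v,w$ with $|v|+|w|\le CG(s)$ and $F_i(q_k,x,v,w)=A(s)$. At this point the gradient of $F_i$ in $(x,v,w)$ has norm at most $CG(s)$. If $m_i$ is the function associated with $F_i$ in Lemma~\ref{talweg}, this means that $m_i(q_k,A(s))\le CG(s)$.

Therefore, whenever $G(s)>0$,
\[
\frac1{G(s)}\le\Lambda_k(A(s)),\qquad\text{where }\Lambda_k(r)=\frac1\delta+\sum_i\frac C{m_i(q_k,r)}.
\]
Since $A$ is $C^1$ and nondecreasing,
\[
\kappa\int G\,ds\le\int_{\{G>0\}}\Lambda_k(A)A'\,ds\le\int_{-\bar A}^{\bar A}\Lambda_k(r)\,dr.
\]
The right-hand side is bounded independently of $k$ by Lemma~\ref{talweg}$(i)$.
\end{proof}

\section{Consequences}\label{S5}

\begin{cor}[\textbf{Analytic energy levels}]
Let $Y$ be a compact regular level of a real-analytic Hamiltonian on a real-analytic symplectic manifold, and let $\omega$ be the restriction of the symplectic form. If $Y$ is of contact type, or merely stable, then Theorems~\ref{ends} and~\ref{compact} hold for every smooth stabilizing form $\lambda$ and every $J$.
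\end{cor}

\begin{proof}
The form $\omega$ is analytic, so Theorem~\ref{grad}$(a)$ applies.
\end{proof}

This covers the unit cotangent bundle of every closed analytic Riemannian manifold. It also covers the regularized bounded energy levels of the planar circular restricted three-body problem below the first critical value, which are of contact type by \cite{AFKP}.

\begin{cor}[\textbf{Convergence to cascades}]\label{cascade}
In the setting of Theorem~\ref{family}, let $\tu_k$ be solutions for $(d\lambda_{q_k},\lambda_{q_k},J_k)$ with bounded genus, number of punctures and energy. A subsequence has a decomposition as in Theorem~\ref{compact} which satisfies $(i)$, the $\tv^j$ being solutions for $(d\lambda_p,\lambda_p,J)$.

Moreover, there is $L_k\to\infty$ such that on each neck cut at $L_k$, the paths of loops $s\mapsto u_k(s,\cdot)$ converge uniformly, once parametrized proportionally to their $C^0$-length. The limit is a Lipschitz path of closed orbits of $\lambda_p$. At each finite end of the neck, its endpoint is the limit orbit of the adjacent curve $\tv^j$.
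\end{cor}

\begin{proof}
Steps 1 and 2 in the proof of Theorem~\ref{compact} apply to converging data. We use them with the constant $\sigma$ of the limit data. By Theorem~\ref{ends} and a diagonal argument, there is $L_k\to\infty$ such that the boundary loops of the necks converge to the limit orbits of the $\tv^j$. The paths have bounded length by Theorem~\ref{family}, and their loops are bounded in $C^2$. So they subconverge to a Lipschitz path.

For any points $s_k$ in a neck, the translates of $\tu_k$ by $s_k$ subconverge to a solution on $\R\times S^1$ of area at most $\sigma$. By Theorem~\ref{neck}, this solution has $G\equiv0$. Hence every loop of the limit path is a closed orbit.
\end{proof}

Our counterexamples use the following construction of Siefring \cite[Theorem 3.1]{Sie}. Let $(W,d\beta)$ be an exact symplectic manifold with a compatible almost complex structure $j$, and let $f$ be a bounded smooth function on $W$. Equip $(\R/2\pi\Z)\times W$ with the contact form $e^f(d\vartheta+\beta)$ and with the lift $J$ of $j$. If $z'=2\pi\nabla f(z)$ for the metric $d\beta(\cdot,j\cdot)$, then
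\begin{equation}\label{lift}
\tu(s,t)=\big(a(s),\vartheta(s)+2\pi t,z(s)\big),\qquad a'=2\pi e^{f(z)},\quad\vartheta'=-\beta(z'),
\end{equation}
is a finite-energy solution.

We take for $W$ the open unit ball of $\C^n$, with $\beta=\mathrm{Im}(\bar z\cdot dz)$ and $j=i$. The analytic embedding
\[
(\vartheta,z)\mapsto e^{i\vartheta}\big(\sqrt{1-|z|^2},z\big)\in S^{2n+1}
\]
pulls the standard contact form $\lambda_{\rm st}$ back to $d\vartheta+\beta$. The restriction of $J$ to any compact set extends to a compatible complex structure on the standard contact distribution of the sphere.

\begin{cor}[\textbf{Quasianalyticity is the exact threshold}]\label{sharp}
For a Denjoy--Carleman class $\cC$ and $n\ge1$, the following are equivalent.
\begin{itemize}
\item[$(a)$] The class $\cC$ is quasianalytic.
\item[$(b)$] For every contact form of class $\cC$ on a closed analytic $(2n+1)$-manifold, every $J$ and every finite-energy solution on $[0,\infty)\times S^1$, the loops $u(s,\cdot)$ converge as $s\to\infty$.
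\end{itemize}
\end{cor}

\begin{proof}
Theorems~\ref{grad} and~\ref{ends} show that $(a)$ implies $(b)$. Assume now that $\cC$ is not quasianalytic, and let $\cC_0$ and $\|\cdot\|_M$ be as in (A3). The spiral
\[
c(\tau)=\Big(\frac12+\frac1{10+\tau}\Big)e^{i\tau}\in\C\times\{0\},\qquad\tau>-5,
\]
is an embedded analytic curve. Choose a tubular neighborhood $\mathcal N\subset\{|z|<0.8\}$ of it. The normal projection defines an analytic function $\tau$ on $\mathcal N$, whose gradient along $c$ is a positive multiple of $c'$.

Let $\psi\in\cC_0$ be nonnegative, positive on $[0,1]$ and supported in $(-1,2)$. For $k\ge0$, let $\eta_k\in\cC_0$ have compact support in $\mathcal N$ and equal $1$ near $c([0,k+2])$. Put
\[
f_k(z)=-\eta_k(z)\int_{\tau(z)}^\infty\psi(r-k)\,dr,\qquad f=\sum_{k\ge0}\varepsilon_kf_k,
\]
where $\varepsilon_k>0$ and $\varepsilon_k\|f_k\|_M\le2^{-k}$. Then $f$ is of class $\cC$ and has compact support in $W$. So $e^f\lambda_{\rm st}$ is a contact form of class $\cC$ on the sphere.

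At $c(\tau)$, with $\tau\ge0$, we have $\nabla f_k=\psi(\tau-k)\nabla\tau$. Thus $\nabla f$ is a positive multiple of $c'$ along $c([0,\infty))$. The gradient line issuing from $c(0)$ runs through this whole spiral and accumulates on a circle. The loops of the solution \eqref{lift} are the Hopf fibers over this line, and they do not converge.
\end{proof}

\begin{rmk}
(a) In particular, uniqueness fails in every Gevrey class of order larger than one. For the forms just constructed, the conclusion of Theorem~\ref{neck} fails as well, since it implies convergence of ends.

(b) The exponent $\mu$ can be arbitrarily small for analytic forms. For an integer $N\ge2$, the function $f=-|z|^{2N}$ extends to a polynomial on the sphere. Along \eqref{lift}, the distance to the limit orbit is then comparable to $s^{-1/(2N-2)}$.
\end{rmk}

\appendix
\section{Appendix: some facts on Denjoy--Carleman classes}

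Let $(M_j)_{j\ge0}$ be a nondecreasing, logarithmically convex sequence with $M_0=1$ and $\sup_{j\ge1}(M_{j+1}/M_j)^{1/j}<\infty$. The \emph{Denjoy--Carleman class} $\cC$ consists of the smooth functions which locally satisfy
\[
|\partial^\alpha f|\le Ch^{|\alpha|}\,|\alpha|!\,M_{|\alpha|}\quad\text{for all }\alpha,
\]
for some $C,h>0$. It is \emph{quasianalytic} if its germs are determined by their Taylor series. The choice $M_j=1$ gives the analytic class, and $M_j=j!^{\,r-1}$ with $r>1$ gives the Gevrey classes, which are not quasianalytic. We use the following results.

\begin{itemize}
\item[(A1)] The class $\cC$ contains the analytic functions. It is stable under products, derivatives, composition, local inversion and integration over a compact parameter interval. The flow of a vector field of class $\cC$ is of class $\cC$ in time, initial point and parameters \cite{Ko80,RS}.
\item[(A2)] If $\cC$ is quasianalytic, the restrictions to compact boxes of functions of class $\cC$ are definable in a polynomially bounded o-minimal structure \cite{RSW}.
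\item[(A3)] Suppose that $\cC$ is not quasianalytic. Let $\cC_0\subset\cC$ be the subclass where the bound above holds for every $h>0$, with $C$ depending on $h$. It is an algebra, stable under primitives in one variable and under composition with analytic maps. It contains nonnegative cutoff functions equal to $1$ near a given compact set and supported in a given neighborhood \cite{Ko73,RS}. For $f\in\cC_0$ with compact support, $\|f\|_M=\sup_{\alpha,z}|\partial^\alpha f(z)|/(|\alpha|!M_{|\alpha|})$ is finite.
\end{itemize}

The last lemma is due in substance to Kurdyka \cite{Ku} and to D'Acunto and Kurdyka \cite{DK}. We include the proof of the form we use. The facts on o-minimal structures that it invokes can be found in \cite{DM}.

\begin{lem}[\textbf{Uniform gradient inequality}]\label{talweg}
Let $\Pi$ and $Q$ be compact boxes, and let $F(q,y)$ belong to a quasianalytic class near $\Pi\times Q$. Put
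\[
m(q,r)=\inf\big\{|\nabla_yF(q,y)|\ ;\ y\in Q,\ F(q,y)=r\big\},\qquad\inf\emptyset=\infty.
\]
\begin{itemize}
\item[$(i)$] $\displaystyle\sup_{q\in\Pi}\int_\R\frac{dr}{m(q,r)}<\infty$.
\item[$(ii)$] For $q\in\Pi$ and $y_0\in Q$, there are $\theta\in(0,\frac12)$ and $C>0$ such that $|F(q,y)-F(q,y_0)|^{1-\theta}\le C|\nabla_yF(q,y)|$ for $y\in Q$ near $y_0$.
\end{itemize}
\end{lem}

\begin{proof}
By (A2) and definable choice, the infimum is attained, for $r\in F(q,Q)$, at a point $y_q(r)$ which depends definably on $(q,r)$. By cell decomposition, $F(q,Q)$ splits into finitely many points and intervals on which every coordinate of $y_q$ is $C^1$ and monotone, and their number is bounded independently of $q$. The total length of these arcs is therefore bounded. Differentiating $F(q,y_q(r))=r$ gives $1\le m(q,r)|y_q'(r)|$, which proves $(i)$.

Let $r_0=F(q,y_0)$. On each side of $r_0$, the definable function $m(q,\cdot)$ is either infinite near $r_0$ or, by $(i)$, finite and positive near $r_0$. In the second case it is asymptotic to $c|r-r_0|^\rho$ for some $c>0$ and $\rho\in\R$, because the structure is polynomially bounded. By $(i)$ again, $\rho<1$. This proves $(ii)$.
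\end{proof}

\end{document}
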